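\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Lap}{Lap}
\DeclareMathOperator{\diag}{diag}

\title{The Density of States of the Anderson Model\\ at Weak Disorder in Dimensions Two and Three}
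\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the density of states of the Anderson model on $\Z^2$ and $\Z^3$ with weak Gaussian disorder is real analytic inside the free band, away from finitely many energies, and that it converges there uniformly to the free density of states as the disorder strength $\lambda$ tends to zero. In particular it stays bounded, as conjectured by Schenker. The proof rests on a local law and diffusive bounds for the resolvent, which we establish in every dimension $d\geq2$ at distance $\lambda^K$ from the real axis, for arbitrary $K$.
\end{abstract}

\section{Introduction}

The density of states (DOS) of a solid records how many electron states per unit volume lie in a given range of energies. For a self-adjoint operator $H$ on $\ell_2(\Z^d)$ it is the measure $\nu_H$, if there is one, such that
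\[
\lim_{R\to\infty}\frac1{|B(0,R)|}\Tr\big(f(H)M_{\chi_{B(0,R)}}\big)=\int_\R f\,\dd\nu_H,\qquad f\in C_c(\R).
\]
Here $M_g$ is multiplication by $g$. This measure can be computed by a Dixmier trace,
\begin{equation}\label{eq:dixmier}
\Tr_\omega(f(H)M_w)=\int_\R f\,\dd\nu_H,\qquad w(x)=(1+|B(0,|x|)|)^{-1}.
\end{equation}
Formulas of this kind were proved for Euclidean space in~\cite{AMSZ}, for discrete spaces in~\cite{AHMSZ}, and for open manifolds by Hekkelman and McDonald~\cite{HM}. They identify the measure but leave its regularity open. This paper concerns that regularity for the standard model of a weakly disordered solid.

The Anderson model is the random operator
\[
H=H_0+\lambda V,\qquad (H_0\psi)(x)=\sum_{y\sim x}\psi(y),\qquad x\in\Z^d,
\]
where the sum is over nearest neighbours, $\lambda>0$, and throughout this paper the $V_x$ are independent standard Gaussian variables. Put $G(z)=(H-z)^{-1}$. By the ergodic theorem, the DOS exists almost surely and is the deterministic measure $\nu_\lambda$ with
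\[
\int_\R\frac{\dd\nu_\lambda(E)}{E-z}=\E\,G_{00}(z),\qquad \im z>0,
\]
see~\cite{AW}. Wegner~\cite{Wegner} proved that $\nu_\lambda$ has a density $\rho_\lambda$ with
\begin{equation}\label{eq:wegner}
\rho_\lambda\leq\lambda^{-1}.
\end{equation}
This bound diverges as $\lambda\to0$, although perturbation theory predicts that $\rho_\lambda$ is smooth and close to the free density $\rho_0$. Schenker~\cite{Schenker} conjectured that $\rho_\lambda$ is bounded uniformly in $\lambda$ near energies where $\rho_0$ is bounded.

Let us describe what is known. In dimension one there are weak disorder expansions~\cite{BK,CK}. In higher dimensions the DOS is analytic at large disorder or large energy~\cite{CFS,ET}, and smoothness results are available where there is localisation~\cite{DKM}. Inside the band at weak disorder, there are H\"older bounds on $\nu_\lambda$ that are uniform in $\lambda$~\cite{FH1,HKS,Schenker}. Recently Fischer and Hasler~\cite{FH2} proved Schenker's conjecture for single-site distributions that are convolutions with a Cauchy law, which have infinite variance. Poirot~\cite{Poirot} controlled the averaged resolvent of a two-dimensional model for $\im z\geq\lambda^{2+\delta}$, with $\delta$ a small constant. Scales of this form are also reached in the work on quantum diffusion by Erd\H{o}s, Salmhofer and Yau~\cite{ESY} and by Black, Drogin and Hern\'andez~\cite{BDH}. For certain three-dimensional random band matrices, Disertori, Pinson and Spencer~\cite{DPS} reached the real axis by supersymmetric methods.

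Our main theorem reaches the real axis for the Anderson model. From now on $I$ is a compact interval with
\[
I\subset(-2d,2d)\setminus\mathcal E,\qquad \mathcal E=\{0\}\cup\{2d-4j\colon 0\leq j\leq d\}.
\]
The set $\mathcal E$ consists of the band centre and the van Hove energies.

\begin{Theorem}\label{T:main}
Let $d\in\{2,3\}$. There exist $c,\lambda_0>0$ such that for $0<\lambda<\lambda_0$ the density $\rho_\lambda$ is real analytic on a neighbourhood of $I$, and
\[
\sup_{E\in I}|\rho_\lambda(E)-\rho_0(E)|\leq\lambda^c.
\]
In particular, by~\eqref{eq:wegner}, $\rho_\lambda$ is bounded on $I$ uniformly in $\lambda>0$.
\end{Theorem}

We deduce this from the following result, which holds in all dimensions $d\geq2$ and replaces the scale $\lambda^{2+\delta}$ by an arbitrary power of $\lambda$. Write $m_0(z)=(H_0-z)^{-1}_{00}$.

\begin{Theorem}\label{T:local}
Let $d\geq2$. There exists $c>0$, depending only on $d$ and $I$, with the following property. Let $K\geq2$ and $\varepsilon,A>0$, and let $\lambda$ be sufficiently small. For $z=E+\ii\eta$ with $E\in I$ and $\lambda^K\leq\eta\leq\lambda^2$, put $\ell=(\lambda^2\eta)^{-1/2}$. Then, with probability at least $1-\lambda^A$,
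\begin{equation}\label{eq:local}
|G_{00}(z)-m_0(E+\ii0)|\leq\lambda^c,\qquad \sum_{|y|\geq\lambda^{-\varepsilon}\ell}|G_{0y}(z)|^2\leq\lambda^A.
\end{equation}
Moreover, with constants independent of $\lambda$ and $z$,
\begin{equation}\label{eq:msd}
\eta\,\E\sum_y|y|^2|G_{0y}(z)|^2\asymp\ell^2.
\end{equation}
\end{Theorem}

The length $\ell$ is the distance covered in time $\eta^{-1}$ by a diffusion with coefficient $\lambda^{-2}$.

To prove Theorem~\ref{T:local} we switch the potential on as a Brownian motion while moving $z$ along a characteristic. This flow comes from random matrix theory~\cite{vSW}, and has been used to prove diffusion for band matrices~\cite{DY,YY}. The use of the noncommutative Khintchine inequality and of Tomas--Stein type bounds for the Anderson model is due to~\cite{BDH}. What is different here is the way the estimates close. We regard the numbers $|G_{xy}|^2$ as conductances, and compare the resulting Dirichlet form with a deterministic one up to a small \emph{relative} error. Such an error grows only logarithmically along the flow. Interpolation then returns a bound on the entries of $G$ with a small gain.

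The passage to the real axis uses the shift $V\mapsto V-\ii\eta/\lambda$ of the Gaussian integral, a device going back to~\cite{CFS,ET}. On a cube of side $\ell$ the shift costs a factor $\exp\big(\frac12\eta^2\ell^d\lambda^{-2}\big)$. If $d<4$ and $\eta$ is a high enough power of $\lambda$, this factor is bounded, and a cluster expansion over such cubes converges.

We do not prove Theorem~\ref{T:main} for $d\geq4$, for non-Gaussian potentials, or at the energies in $\mathcal E$. In Section~\ref{S:apps} we show that in every dimension $d\geq2$ the measures $\nu_\lambda$ are uniformly H\"older continuous on $I$ with any exponent below one.

\section{Preliminaries}

\subsection{Operator theory}

We write $|x|$ for the maximum norm on $\Z^d$, and for the induced distance to the origin on $\T_N=(\Z/N\Z)^d$ and on $(\R/2\pi\Z)^d$. The standard basis vectors are $\delta_x$. The symbols $\|\cdot\|_p$, $\|\cdot\|_{p\to q}$, $\|\cdot\|$ and $\|\cdot\|_{\HS}$ denote the $\ell_p$-norm of a vector, the norm of an operator $\ell_p\to\ell_q$, the norm of an operator on $\ell_2$, and the Hilbert--Schmidt norm. The entrywise product of matrices is $A\circ B$. Inside a product of matrices, a function stands for a diagonal matrix. The constants in $\lesssim$ and $\asymp$ never depend on $\lambda$. An event has \emph{overwhelming probability} if its complement has probability $O(\lambda^A)$ for every $A$.

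For any real potential on $\Z^d$ or $\T_N$ and $0<\eta=\im z\leq1$, the resolvent is a complex symmetric matrix satisfying
\begin{equation}\label{eq:basic}
\|G\|\leq\eta^{-1},\qquad GG^*=\eta^{-1}\im G,\qquad |G_{xy}|\lesssim\eta^{-1}\e^{-c_d\eta|x-y|}.
\end{equation}
The last bound is the Combes--Thomas estimate~\cite{AW}. Suppose that a potential on $\Z^d$ and one on $\T_N$ agree on a fundamental cube centred at $0$. By~\eqref{eq:basic} and the resolvent identity, the corresponding entries $G_{0y}$ differ by $O\big(N^d\eta^{-2}\e^{-c_d\eta N/3}\big)$.

For a real symmetric matrix $C$ on $\T_N$, put $\Lap(C)=\diag(C1)-C$. This operator annihilates constants, and
\[
\langle f,\Lap(C)f\rangle=\frac12\sum_{x,y}C_{xy}|f_x-f_y|^2.
\]

\begin{Lemma}\label{L:tame}
Let $G$ be a matrix and $D$ a diagonal matrix on $\T_N$. For $p>0$,
\[
\sum_{x,y}|x-y|^p|(GDG)_{xy}|^2\lesssim_p\|D\|^2\|G\|^2\sum_{x,y}|x-y|^p|G_{xy}|^2.
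\]
\end{Lemma}
\begin{proof}
Let $\psi\colon\R^d\to[0,1]$ be smooth, equal to $1$ for $|x|\leq\frac12$ and to $0$ for $|x|\geq1$. For $0<u\leq N/4$, put $G'_{xy}=\psi((x-y)/u)G_{xy}$. By Poisson summation, the Fourier coefficients of $\psi(\cdot/u)$ on $\T_N$ have bounded $\ell_1$-norm, so $\|G'\|\lesssim\|G\|$. The entries of $G'DG'$ vanish for $|x-y|>2u$, and
\[
GDG-G'DG'=(G-G')DG+G'D(G-G').
\]
Therefore
\[
\sum_{|x-y|>2u}|(GDG)_{xy}|^2\lesssim\|D\|^2\|G\|^2\sum_{|x-y|>u/2}|G_{xy}|^2.
\]
For $u>N/4$ the left-hand side is zero. Now integrate against $u^{p-1}\dd u$.
\end{proof}

\subsection{Matrix-valued martingales}

We need a well-known form of the noncommutative Khintchine inequality, compare~\cite{Tropp}.

\begin{Lemma}\label{L:mart}
Let $B_y$ be finitely many independent standard Brownian motions. Let $A_y(t)$ be bounded, progressively measurable, complex symmetric $n\times n$ matrices such that $\int_0^\infty\|\sum_yA_y^*A_y\|\,\dd t\leq v$ almost surely, for a constant $v>0$. Then
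\[
\mathbb P\bigg(\sup_t\bigg\|\sum_y\int_0^tA_y\,\dd B_y\bigg\|\geq u\sqrt v\bigg)\leq2n\,\e^{-u^2/2},\qquad u>0.
\]
\end{Lemma}
\begin{proof}
Put $\tilde A_y=\left(\begin{smallmatrix}0&A_y\\A_y^*&0\end{smallmatrix}\right)$ and $Y_t=\sum_y\int_0^t\tilde A_y\,\dd B_y$. The largest eigenvalue of $Y_t$ is the norm to be estimated, and $\|\sum\tilde A_y^2\|=\|\sum A_y^*A_y\|$ by symmetry. For Hermitian matrices, the second derivative of $\Tr\e^Y$ in the direction $A$ is at most $\Tr(A^2\e^Y)$. By It\^o's formula,
\[
\exp\bigg({-\frac{\beta^2}2}\int_0^t\Big\|\sum_y\tilde A_y^2\Big\|\bigg)\Tr\e^{\beta Y_t}
\]
is thus a positive supermartingale starting at $2n$. Apply the maximal inequality with $\beta=u/\sqrt v$.
\end{proof}

\subsection{Preliminaries on the free resolvent}

The symbol of $H_0$ is $e(p)=2\sum_j\cos p_j$. Let $M(x)=(H_0-z)^{-1}_{0x}$ and $\gamma=\im z$, and define
\[
\theta(k)=\frac{\gamma}{\im m_0(z)}\sum_x|M(x)|^2\e^{\ii k\cdot x}.
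\]
By~\eqref{eq:basic}, this is the characteristic function of a symmetric probability measure.

\begin{Lemma}\label{L:free}
Let $d\geq2$. There is $\alpha\in(0,1)$ such that, for $\re z\in I$ and sufficiently small $\gamma>0$,
\begin{enumerate}\itemsep=0pt
\item[$(i)$] $|M(x)|\lesssim(1+|x|)^{-\alpha}$, the function $m_0$ is Lipschitz, and $\im m_0(z)\asymp1$,
\item[$(ii)$] $|\theta(k)|\lesssim(\gamma/|k|)^\alpha$ and $1-\theta(k)\asymp\min(1,|k|^2/\gamma^2)$,
\item[$(iii)$] $\gamma\big|\sum_xM(x)^2\e^{\ii k\cdot x}\big|\lesssim\gamma^\alpha$ for all $k$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $I'\subset(-2d,2d)\setminus\mathcal E$ be a compact interval containing $I$ in its interior. For $E\in I'$, the set $F_E=\{e=E\}$ is a nonsingular real analytic hypersurface. Its part in $[0,\pi]^d$ is convex in the coordinates $\cos p_j$, and meets $\{p_j\in\{0,\pi\}\}$ for each $j$. Hence $F_E$ is connected.

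Let $\mathcal A$ be the real span of the functions $\cos p_j$ and $\sin p_j$, with any norm. No nonzero $a\in\mathcal A$ vanishes on a nonempty open subset of $F_E$. Indeed, it would then vanish on all of $F_E$. The reflections $p_j\mapsto-p_j$ show that it has no sine terms. It is then a linear function of $(\cos p_j)_j$ which vanishes on an open piece of the hyperplane $\sum\cos p_j=E/2\neq0$, so it is zero. It follows also that $p\mapsto x\cdot p$, $x\neq0$, is not constant on an open subset of $F_E$, since otherwise $v\cdot\nabla e\in\mathcal A$ would vanish there for every $v\perp x$.

By analyticity, at each point of $F_E$ some tangential derivative of $a$ of order at least zero, and some tangential derivative of $x\cdot p$ of order at least one, is nonzero. By compactness, the orders are bounded above and the sizes bounded below, uniformly for $E\in I'$ and $\|a\|=|x|=1$. Disintegrate the normalised Haar measure as $\dd p=\dd\sigma_E\,\dd E$. Van der Corput's lemma~\cite[Chapter VIII]{Stein} and its sublevel set version~\cite{CCW}, applied in charts, give $\beta\in(0,1)$ such that
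\begin{equation}\label{eq:vdc}
\bigg|\int\e^{\ii x\cdot p}\,\dd\sigma_E\bigg|\lesssim(1+|x|)^{-\beta},\qquad \sigma_E\{|a|\leq u\}\lesssim(u/\|a\|)^\beta.
\end{equation}

For $(i)$, write $M(x)=\int\e^{\ii x\cdot p}(e(p)-z)^{-1}\dd p$, and take $\chi\in C_c^\infty(I')$ equal to $1$ near $I$. The part of the integral with weight $1-\chi(e(p))$ decays rapidly in $x$. The other part is the Cauchy integral of $g(E)=\chi(E)\int\e^{\ii x\cdot p}\dd\sigma_E$. Since $|g|\lesssim(1+|x|)^{-\beta}$ and $|g'|\lesssim1+|x|$, this is $O\big((1+|x|)^{-\beta}\log(2+|x|)\big)$. The statements on $m_0$ hold because $\rho_0$ is smooth and positive on $I'$.

The Fourier transforms of $|M|^2$ and $M^2$ are both bounded in modulus by
\[
J(k)=\int\frac{\dd p}{|e(p)-z|\,|e(p+k)-z|}.
\]
The function $a_k(p)=e(p+k)-e(p)$ lies in $\mathcal A$ and $\|a_k\|\asymp|k|$. By symmetry we may restrict the integral to $|e(p)-z|\leq|e(p+k)-z|$. There the integrand is bounded if $e(p)\notin I'$, and is always $O\big(|e(p)-z|^{\alpha-2}|a_k(p)|^{-\alpha}\big)$, where $\alpha=\beta/2$. By~\eqref{eq:vdc},
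\begin{equation}\label{eq:J}
\gamma J(k)\lesssim(\gamma/|k|)^\alpha.
\end{equation}
This gives the first bound in $(ii)$, and shows that $\theta(k)\leq\frac12$ for $|k|\geq C\gamma$. For smaller $k\neq0$, choose an integer $j$ with $C\gamma\leq j|k|\leq2C\gamma$. Then $\frac12\leq1-\theta(jk)\leq j^2(1-\theta(k))$, which proves the lower bound on $1-\theta$. The upper bound follows from $\sum|x|^2|M(x)|^2\lesssim\int|e-z|^{-4}\dd p\lesssim\gamma^{-3}$.

By~\eqref{eq:J}, it suffices to prove $(iii)$ for $|k|\leq u_0$, with $u_0$ a small constant. In the integral $\int(e(p)-z)^{-1}(e(p+k)-z)^{-1}\dd p$, deform $p$ to $p-\ii u\nabla e(p)$, $0\leq u\leq u_0$. Where $e(p)\notin I'$, the real parts of both denominators stay away from zero. Where $e(p)\in I'$, both imaginary parts are at most $-\gamma-c'u$ for some $c'>0$. So the deformation is allowed, and the integral is $O(1)$.
\end{proof}

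\section{Proof of Theorem~\ref{T:local}}

Fix $K$ and $z$ as in the theorem. Let $\alpha$ be given by Lemma~\ref{L:free} for an interval slightly larger than $I$, and put
\[
N=\lceil\lambda^{-K-3}\rceil,\qquad \Lambda=\log\frac1\lambda,\qquad \kappa=\frac\alpha{4d},\qquad \xi=\min\Big(\frac\kappa{2d},\frac\varepsilon3\Big).
\]
By~\eqref{eq:basic} and the remark following it, it suffices to prove the theorem on $\T_N$, where we work for the rest of this section. For $\gamma\asymp\lambda^2$, periodisation changes the quantities in Lemma~\ref{L:free} by less than any power of $\lambda$. The estimates of that lemma therefore hold on $\T_N$, with $k\in\frac{2\pi}N\Z^d$.

For a large constant $C$, the map $\zeta\mapsto z+\lambda^2(H_0-\zeta)^{-1}_{00}$ sends the rectangle $|\re\zeta-E|\leq C\lambda^2$, $C^{-1}\lambda^2\leq\im\zeta\leq C\lambda^2$ into itself. Let $z_0$ be a fixed point, and set
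\[
M=(H_0-z_0)^{-1},\qquad m=M_{00},\qquad \mu=\im m\asymp1,\qquad \gamma=\im z_0\asymp\lambda^2.
\]
Let $B(t)$ be the diagonal matrix of independent standard Brownian motions $B_y(t)$, $y\in\T_N$. For $0\leq t\leq\lambda^2$, define
\[
z_t=z_0-tm,\qquad \eta_t=\gamma-t\mu,\qquad \ell_t=(\lambda^2\eta_t)^{-1/2},\qquad G_t=(H_0+B(t)-z_t)^{-1}.
\]
Then $G_0=M$, and $G_{\lambda^2}$ has the law of $G(z)$. We usually omit the subscript $t$, so in this section $\eta$ and $\ell$ depend on time. Note that
\[
\lambda^K\leq\eta\lesssim\lambda^2,\qquad \int_0^{\lambda^2}\frac{\dd t}{\eta}\lesssim\Lambda.
\]

Put $D_x=G_{xx}-m$ and $S_{xy}=|G_{xy}|^2$. It\^o's formula gives
\begin{align}
\dd G&=-G\,\dd B\,G+GDG\,\dd t,\label{eq:dG}\\
\dd S&=-\sum_yC_y\,\dd B_y+(S^2+F)\,\dd t,\label{eq:dS}
\end{align}
where $S^2$ is the matrix square and
\[
(C_y)_{xx'}=2\re\big(\overline{G_{xx'}}G_{xy}G_{yx'}\big),\qquad F=2\re\big(\overline G\circ(GDG)\big).
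\]
We will compare $S$ with the convolution operator $T=S_0(1-tS_0)^{-1}$. Since $t\|S_0\|=t\mu/\gamma<1$, it has nonnegative entries. It satisfies $\partial_tT=T^2$ and $T1=\mu/\eta$. Define
\[
\cL=\Lap(S),\qquad L=\Lap(T)=\frac\mu\eta-T,\qquad\text{so that}\qquad \partial_tL=\frac{2\mu}\eta L-L^2.
\]

\begin{Lemma}\label{L:det}
The symbols of $L$ and $T$ satisfy
\[
\eta\hat L(k)\asymp\min(1,\ell^2|k|^2),\qquad \eta|\hat T(k)|\lesssim(\ell|k|)^{-\alpha}.
\]
Furthermore, $\eta\sum_y|y|^2T_{0y}\asymp\ell^2$.
\end{Lemma}
\begin{proof}
With $\theta$ as in Lemma~\ref{L:free}, we have
\[
\hat T=\frac{\mu\theta}{\eta+(\gamma-\eta)(1-\theta)},\qquad \eta\hat L=\frac{\mu\gamma(1-\theta)}{\eta+(\gamma-\eta)(1-\theta)}.
\]
The denominator is comparable to $\eta+\min(\gamma,|k|^2/\gamma)$, and $\ell^2\asymp(\gamma\eta)^{-1}$. This gives the estimate on $\hat L$, and the one on $\hat T$ for $|k|\leq\gamma$. For $|k|\geq\gamma$ we get $\eta|\hat T|\lesssim(\ell\gamma)^{-2}(\gamma/|k|)^\alpha$, which suffices as $\ell\gamma\gtrsim1$. For the last claim, take $k$ to be $2\pi/N$ times a coordinate vector in $\hat L(k)=\sum_yT_{0y}(1-\cos k\cdot y)$, and sum over the coordinates.
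\end{proof}

We choose exponents independent of $\lambda$ as follows. Take $r\geq4d/\alpha$ so large that $\kappa(r-2)\geq K$ and $N^{2d/r}\leq\lambda^{-1/2}$. Put $\iota=2\xi\alpha/r$, and take $q\geq2$ so large that $N^{d/q}\leq\lambda^{-\iota/2}$. We follow three quantities:
\[
X=\max_x\|(G-M)\delta_x\|_r,\qquad Z=L^{-1/2}(\cL-L)L^{-1/2},\qquad R=\eta\,G\circ G.
\]
The operator $Z$ acts on functions of mean zero. Initially $X=0$, $Z=0$, and $\|R\|\lesssim\lambda^{2\alpha}$ by Lemma~\ref{L:free}$(iii)$. Let $\tau$ be the first time at which
\[
X\geq\lambda^{2\kappa}\qquad\text{or}\qquad\|Z\|\geq\lambda^\kappa\qquad\text{or}\qquad\|R\|\geq\lambda^\kappa,
\]
with $\tau=\lambda^2$ if there is none. Call $x$ and $y$ \emph{near} if $|x-y|\leq\lambda^{-1/d}$, and \emph{far} otherwise. Each site is near $O(\lambda^{-1})$ sites. Finally, let $(\Pi f)(x)$ be the average of $f$ over the cube $\{y\colon|y-x|\leq\lambda^\xi\ell\}$.

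\begin{Lemma}\label{L:apriori}
The following hold for $t\leq\tau$.
\begin{enumerate}\itemsep=0pt
\item[$(i)$] $\|D\|_\infty\leq\lambda^{2\kappa}$, $\|G\delta_x\|_r\lesssim1$ and $\|G\delta_x\|_2^2=(S1)_x=(\mu+\im D_x)/\eta$. The restriction of $G\delta_x$ to the sites far from $x$ has $\ell_r$-norm $O(\lambda^{2\kappa})$.
\item[$(ii)$] $\|G\|_{2\to r}^2\lesssim\eta^{-1}$.
\item[$(iii)$] For every matrix $W$, we have $\sum_{x,y}|G_{xy}|^2|(WG)_{xy}|^2\lesssim\lambda^{4\kappa}\eta^{-2}\|W\|_{\HS}^2$.
\item[$(iv)$] For $2\leq s<\infty$, we have $\|(1-\Pi)S\|_{s\to s}+\|S(1-\Pi)\|_{s\to s}\lesssim\lambda^{2\xi\alpha/s}\eta^{-1}$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Part $(i)$ follows from $X\leq\lambda^{2\kappa}$, Lemma~\ref{L:free}$(i)$ and~\eqref{eq:basic}.

Let $r'$ be the exponent dual to $r$. Young's inequality gives $\|M\|_{r'\to r}\leq\|M\delta_0\|_{r/2}\lesssim1$. Since $\|G-M\|_{1\to\infty}\leq\lambda^{2\kappa}$ and $\|G-M\|\leq2\lambda^{-K}$, the Riesz--Thorin theorem gives $\|G-M\|_{r'\to r}\lesssim1$. Hence $\|G\|_{2\to r}^2=\eta^{-1}\|\im G\|_{r'\to r}\lesssim\eta^{-1}$.

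In $(iii)$, the far pairs contribute $O(\lambda^{4\kappa}\|WG\|_{\HS}^2)$. For the near pairs, use $|(WG)_{xy}|^2\lesssim\eta^{-1}\sum_{x'}|W_{xx'}|^2$. Their contribution is $O(\lambda^{-1}\eta^{-1}\|W\|_{\HS}^2)$, which is acceptable because $\eta\lesssim\lambda^2$.

We have $S-T=\eta^{-1}\im D-L^{1/2}ZL^{1/2}$, so $\eta\|S-T\|\lesssim\lambda^\kappa$. As $|1-\hat\Pi(k)|\lesssim(\lambda^\xi\ell|k|)^\alpha$, Lemma~\ref{L:det} gives $\eta\|(1-\Pi)T\|\lesssim\lambda^{\xi\alpha}$. This proves $(iv)$ for $s=2$. Both operators have norm $O(\eta^{-1})$ on $\ell_\infty$, and interpolation completes the proof.
\end{proof}

\begin{Proposition}\label{P:tau}
With overwhelming probability, $\tau=\lambda^2$.
\end{Proposition}
\begin{proof}
All processes are stopped at $\tau$, and Lemma~\ref{L:mart} is always applied with $u=\Lambda$. We show that with overwhelming probability none of the three thresholds is attained. By continuity this proves the proposition.

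\emph{Step 1: the operator $Z$.} Put $b=\eta^{-1}\im D$, so that $\cL=\mu/\eta+b-S$. Square this identity and apply $\Lap$. Since $\Lap$ vanishes on diagonal matrices and $\Lap(\cL^2)=-\cL^2$, we get
\[
\Lap(S^2)=\frac{2\mu}\eta\cL-\cL^2+\Lap(bS+Sb).
\]
Combining this with~\eqref{eq:dS} and the equation for $L$ yields
\begin{equation}\label{eq:dZ}
\dd Z=\Big({-\tfrac12}(LZ+ZL)-ZLZ+L^{-1/2}\Lap(bS+Sb+F)L^{-1/2}\Big)\dd t+\dd Y,
\end{equation}
where $\dd Y=-\sum_yL^{-1/2}\Lap(C_y)L^{-1/2}\dd B_y$ and $Y_0=0$.

Let $f$ be a real function. Then $\|[f,G]\|_{\HS}^2=2\langle f,\cL f\rangle\leq4\langle f,Lf\rangle$, and
\[
\langle f,\Lap(F)f\rangle=\re\big\langle[f,G],\,[f,G]DG+GD[f,G]\big\rangle_{\HS}.
\]
Also $|(bS+Sb)_{xy}|\leq2\|b\|_\infty S_{xy}$. So the last drift term in~\eqref{eq:dZ} has norm $O(\lambda^{2\kappa}\eta^{-1})$. The same bound holds for $ZLZ$.

For the martingale, observe that
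\[
g_y(x):=(\Lap(C_y)f)(x)=2\re\big(G_{xy}(WG)_{xy}\big),\qquad W=[f,\overline G].
\]
Lemma~\ref{L:apriori}$(iii)$ and the Cauchy--Schwarz inequality give, respectively,
\[
\sum_y\|g_y\|_2^2\lesssim\lambda^{4\kappa}\eta^{-2}\langle f,Lf\rangle,\qquad \sum_y\|g_y\|_1^2\lesssim\eta^{-1}\|WG\|_{\HS}^2\lesssim\eta^{-3}\langle f,Lf\rangle.
\]
Since $d\geq2$, we have $N^{-d}\sum_{k\neq0}|k|^{-2}\lesssim\Lambda$. By Lemma~\ref{L:det}, every $g$ of mean zero therefore satisfies
\[
\|L^{-1/2}g\|_2^2\lesssim\eta\|g\|_2^2+\Lambda\eta\ell^{-2}\|g\|_1^2.
\]
As $\ell^{-2}=\lambda^2\eta$, it follows that
\[
\sum_y\|L^{-1/2}g_y\|_2^2\lesssim(\lambda^{4\kappa}+\Lambda\lambda^2)\eta^{-1}\langle f,Lf\rangle.
\]
Lemma~\ref{L:mart} applies with $v\lesssim\Lambda\lambda^{4\kappa}$, and gives $\sup_t\|Y\|\lesssim\Lambda^{3/2}\lambda^{2\kappa}$.

Now $U=Z-Y$ satisfies $\partial_tU=-\frac12(LU+UL)+O(\Lambda^{3/2}\lambda^{2\kappa}\eta^{-1})$ in operator norm. The homogeneous equation is contractive because $L\geq0$. Hence
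\[
\|Z\|\lesssim\Lambda^{5/2}\lambda^{2\kappa}=o(\lambda^\kappa).
\]

\emph{Step 2: the operator $R$.} By~\eqref{eq:dG},
\[
\dd R=\big(\eta^{-1}(R^2-\mu R)+2\eta\,G\circ(GDG)\big)\dd t-2\eta\sum_yA_y\,\dd B_y,
\]
where $(A_y)_{xx'}=G_{xx'}G_{xy}G_{yx'}$. We have
\begin{equation}\label{eq:schur}
\sum_y|G_{xy}||(GDG)_{xy}|\leq\|G\delta_x\|_2\|GDG\delta_x\|_2\lesssim\lambda^{2\kappa}\eta^{-2}.
\end{equation}
By Schur's test, the drift of $R$ is $-\mu R/\eta+O(\lambda^{2\kappa}\eta^{-1})$. Since $(A_yf)(x)=G_{xy}(GfG)_{xy}$, Lemma~\ref{L:apriori}$(iii)$ with $W=Gf$ gives $\eta^2\sum_y\|A_yf\|_2^2\lesssim\lambda^{4\kappa}\eta^{-1}\|f\|_2^2$. Arguing as at the end of Step~1, we find
\[
\|R\|\lesssim\lambda^{2\alpha}+\Lambda^{5/2}\lambda^{2\kappa}=o(\lambda^\kappa).
\]

\emph{Step 3: the entries of $G$.} Write
\begin{equation}\label{eq:duhamel}
G_t-M=\cN_t+\int_0^tGDG\,\dd t',\qquad \cN_t=-\int_0^tG\,\dd B\,G.
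\end{equation}
The quadratic variation of $\cN_{xy}$ is $\int(S^2)_{xy}\dd t$, which is at most $\lambda^{-4K}$. Stop this martingale when its quadratic variation reaches $2^j\lambda^2$, for $0\leq j\lesssim\Lambda$, and apply Lemma~\ref{L:mart} with $n=1$. A union bound shows that with overwhelming probability
\begin{equation}\label{eq:entry}
|\cN_{xy}(t)|^2\leq2\Lambda^2\Big(\lambda^2+\int_0^t(S^2)_{xy}\,\dd t'\Big)\qquad\text{for all }x,y,t.
\end{equation}

Let $s=r/2$, and split $S\delta_x=f+g$ into its parts near and far from $x$. By Lemma~\ref{L:apriori}$(i)$,
\[
\|f\|_1\lesssim\lambda^{-1},\qquad \|g\|_1\lesssim\eta^{-1},\qquad \|g\|_s\lesssim\lambda^{4\kappa}.
\]
Using Lemma~\ref{L:apriori}$(iv)$ and $(\lambda^\xi\ell)^{-d}\leq\lambda^{2-2\xi}\eta$, we obtain
\begin{align*}
\|Sf\|_s&\leq\|f\|_1\max_y\|S\delta_y\|_s\lesssim\lambda^{-1}\lesssim\lambda\eta^{-1},\\
\|(1-\Pi)Sg\|_s&\lesssim\lambda^{4\kappa+2\iota}\eta^{-1},\\
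\|\Pi Sg\|_s&\lesssim N^{d/s}(\lambda^\xi\ell)^{-d}\|Sg\|_1\lesssim\lambda\eta^{-1}.
\end{align*}
Since $4\kappa+2\iota\leq1$, this gives $\|S^2\delta_x\|_s\lesssim\lambda^{4\kappa+2\iota}\eta^{-1}$. Taking the $\ell_s$-norm in $y$ in~\eqref{eq:entry}, we conclude that
\[
\max_x\|\cN\delta_x\|_r\lesssim\Lambda^{3/2}\lambda^{2\kappa+\iota}.
\]

The diagonal of~\eqref{eq:duhamel} is the vector equation $D=(\cN_{xx})_x+\int_0^t\eta^{-1}RD\,\dd t'$. Interpolating between $\|R\|\leq\lambda^\kappa$ and $\|R\|_{\infty\to\infty}\lesssim1$ gives $\|R\|_{q\to q}\lesssim\lambda^{2\kappa/q}=o(\Lambda^{-1})$. By Gr\"onwall's inequality,
\[
\|D\|_\infty\leq\|D\|_q\lesssim N^{d/q}\Lambda^{3/2}\lambda^{2\kappa+\iota}\leq\Lambda^{3/2}\lambda^{2\kappa+\iota/2}.
\]
Finally, $\|GDG\delta_x\|_r\lesssim\eta^{-1}\|D\|_\infty$ by Lemma~\ref{L:apriori}$(ii)$. Hence~\eqref{eq:duhamel} gives $X\lesssim\Lambda^{5/2}\lambda^{2\kappa+\iota/2}=o(\lambda^{2\kappa})$.
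\end{proof}

Since $|m-m_0(E+\ii0)|\lesssim\lambda^2$, the proposition proves the first inequality in~\eqref{eq:local} with $c=\kappa$. It also proves~\eqref{eq:msd}. Indeed, if $\tau=\lambda^2$ then $\frac12L\leq\cL\leq2L$ at the final time. Testing this on the functions $\e^{2\pi\ii x_j/N}$ gives $\eta N^{-d}\sum_{x,y}|x-y|^2S_{xy}\asymp\ell^2$. The left-hand side is always bounded by a fixed power of $\lambda^{-1}$, so we may take expectations and use translation invariance.

It remains to prove rapid decay beyond the diffusive length. The bound on $Z$ controls the tails of the rows of $S$ on average, and we first show that every single row has a small tail. Put
\[
\varrho=\lambda^{-2\xi}\ell_{\lambda^2},\qquad \varphi(x)=\min(1,|x|/\varrho),\qquad h(x)=\eta\sum_yS_{xy}\varphi(x-y).
\]
The length $\varrho$ does not depend on time.

\begin{Lemma}\label{L:tail}
With overwhelming probability, $\|h\|_\infty<\lambda^{\xi/4}$ for all $t\leq\tau$.
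\end{Lemma}
\begin{proof}
We first show that $\|\Pi h\|_\infty\lesssim\lambda^\xi$. Let $Q$ be a cube of radius $\lambda^\xi\ell$, and let $\chi$ be the indicator function of the concentric cube of radius $\lambda^{-\xi}\ell$. For $x\in Q$,
\[
h(x)\leq\eta\sum_yS_{xy}(1-\chi_y)+O(\lambda^\xi)=\eta(\cL\chi)(x)+O(\lambda^\xi).
\]
By Lemma~\ref{L:det} and Chebyshev's inequality, $\eta(L\chi)(x)\lesssim\lambda^{2\xi}$ on $Q$. Since $\eta\|\cL-L\|\lesssim\lambda^\kappa$, the average of $\eta(\cL-L)\chi$ over $Q$ is
\[
O\big(\lambda^\kappa\|\chi\|_2|Q|^{-1/2}\big)=O(\lambda^{\kappa-\xi d})=O(\lambda^\xi).
\]
This proves the claim.

Next, $\varphi$ is subadditive, so
\[
\eta\sum_y(S^2)_{xy}\varphi(x-y)\leq\frac{\mu+\lambda^{2\kappa}}\eta h(x)+(Sh)(x).
\]
We have $0\leq h\lesssim1$ and $\partial_t\eta=-\mu$. By~\eqref{eq:dS} and~\eqref{eq:schur}, the drift of $h(x)$ is therefore at most $(Sh)(x)+O(\lambda^{2\kappa}\eta^{-1})$.

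To estimate the martingale part of $h(x)$, apply Lemma~\ref{L:apriori}$(iii)$ to the matrix whose only nonzero row is $W_{xx'}=\overline{G_{xx'}}\varphi(x-x')$. The quadratic variation is $O(\Lambda\lambda^{4\kappa})$. With overwhelming probability, the martingale parts are thus $O(\Lambda^{3/2}\lambda^{2\kappa})$ for all $x$ and $t$. At $t=0$ we have $h\lesssim\lambda^{2\xi}$ by Lemma~\ref{L:det}.

Writing $Sh=S\Pi h+S(1-\Pi)h$ and using Lemma~\ref{L:apriori}$(iv)$, we arrive at
\[
\|h_t\|_q\lesssim N^{d/q}\Lambda\lambda^\xi+\lambda^{2\xi\alpha/q}\int_0^t\eta^{-1}\|h\|_q\,\dd t'.
\]
Since $\iota\leq\xi$, Gr\"onwall's inequality gives $\|h\|_\infty\lesssim\Lambda\lambda^{\xi/2}$.
\end{proof}

Let $\tau'$ be the minimum of $\tau$ and the first time at which $\|h\|_\infty\geq\lambda^{\xi/4}$. Then $\tau'=\lambda^2$ with overwhelming probability. For $p\geq1$, put $\Phi=\sum_{x,y}|x-y|^pS_{xy}$.

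\begin{Proposition}\label{P:moments}
There is an exponent $K'$, independent of $p$, such that for small $\lambda$
\[
\E\big(\Phi_{\lambda^2}\,1_{\{\tau'=\lambda^2\}}\big)\lesssim_p\lambda^{-K'}\varrho^p.
\]
\end{Proposition}
\begin{proof}
For $u,v\geq0$ we have
\[
(u+v)^p\leq2u^p+2v^p+c_p\min(u,v)^p,\qquad \min(u,v)^p\leq\varrho^p+u^p\min(1,v/\varrho).
\]
Apply this with $u=|x-x'|$ and $v=|x'-y|$. For $t\leq\tau'$ it gives
\[
\sum_{x,y}|x-y|^p(S^2)_{xy}\leq\frac{4(\mu+\lambda^{2\kappa})+c_p\lambda^{\xi/4}}\eta\,\Phi+O_p\big(N^d\varrho^p\eta^{-2}\big).
\]
By Lemma~\ref{L:tame} and the Cauchy--Schwarz inequality, $\sum|x-y|^p|F_{xy}|\lesssim_p\lambda^{2\kappa}\eta^{-1}\Phi$. For small $\lambda$, the drift of $\Phi$ is therefore at most $6\mu\Phi/\eta+O_p(N^d\varrho^p\eta^{-2})$. The drift of $\eta^6\Phi$ is then at most $O_p(N^d\varrho^p)$, and optional stopping yields
\[
\E\big(\eta_{\tau'}^6\Phi_{\tau'}\big)\lesssim_p\Phi_0+N^d\varrho^p.
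\]
By~\eqref{eq:basic}, $\Phi_0\lesssim_pN^d\gamma^{-2-d-p}$. Since $\gamma^{-1}\lesssim\varrho$ and $\eta\geq\lambda^K$, the result follows.
\end{proof}

At the final time we have $\lambda^{-\varepsilon}\ell\geq\lambda^{-\xi}\varrho$, and so
\[
\sum_{|y|\geq\lambda^{-\varepsilon}\ell}|G_{0y}|^2\leq\lambda^{\xi p}\varrho^{-p}\Phi.
\]
Proposition~\ref{P:moments} with $p$ large and Markov's inequality give the second inequality in~\eqref{eq:local}. Theorem~\ref{T:local} is proved.

\section{Dimensions two and three}

We now prove Theorem~\ref{T:main}. Let $d\in\{2,3\}$, and put
\[
\eta=\lambda^{12},\qquad \beta=\eta/\lambda,\qquad n=\lceil\lambda^{-43/6}\rceil.
\]
Thus $n$ exceeds the diffusive length $\lambda^{-7}$ by a power of $\lambda^{-1}$, while
\begin{equation}\label{eq:cost}
n^d\beta^2\lesssim\lambda^{1/2}.
\end{equation}
This is the only place where $d\leq3$ is used.

Let $I'\subset(-2d,2d)\setminus\mathcal E$ be a compact interval containing $I$ in its interior. Let $\Omega$ be the set of $z$ with $\re z$ in the interior of $I'$ and $|\im z|<\eta/2$. In this section $N$ is a multiple of $n$, which will tend to infinity with $\lambda$ fixed. For $\im z>0$, let $g_N(z)=\E\,G_{00}(z)$ on $\T_N$.

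The resolvent is bounded and analytic in each $V_x$ on the closed lower half-plane. Shifting every contour of integration by $-\ii\beta$ gives
\begin{equation}\label{eq:shift}
g_N(z)=\E\bigg(G_{00}(z+\ii\eta)\prod_{x\in\T_N}\Xi_x\bigg),\qquad \Xi_x=\exp\big(\ii\beta V_x+\beta^2/2\big).
\end{equation}
The right-hand side continues $g_N$ analytically to $\im z>-\eta$. The $\Xi_x$ are independent with mean one. By~\eqref{eq:cost}, their product over a cube of side $n$ has modulus at most $2$.

\begin{Proposition}\label{P:uniform}
There is $c>0$ such that, for small $\lambda$ and all sufficiently large $N$,
\[
|g_N(z)-m_0(\re z+\ii0)|\leq\lambda^c,\qquad z\in\Omega.
\]
\end{Proposition}

Fix $z\in\Omega$ and put $\zeta=z+\ii\eta$. We will expand $G_{00}(\zeta)$ into terms that each depend on few of the $V_x$. Divide $\T_N$ into cubes of side $n$, called \emph{blocks}. Distances between blocks are measured in the maximum norm of the lattice of blocks. For a union of blocks $Y$, let $Y^{(j)}$ be the union of the blocks within distance $j$ of $Y$, and let $\#Y$ be the number of blocks in $Y$. Let $\delta=\lambda^A$, where $A$ is a large constant chosen below.

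\begin{Definition}
A block $Q$ is \emph{good} if every function $u$ with $(H-\zeta)u=0$ on $Q^{(1)}$ satisfies $\|1_Qu\|_2\leq\delta\|1_{Q^{(2)}}u\|_2$. Otherwise it is \emph{bad}.
\end{Definition}

This property depends only on the potential in $Q^{(1)}$, so its probability can be computed on $\Z^d$. There a function $u$ as above satisfies $1_Qu=1_QG(\zeta)[H_0,1_{Q^{(1)}}]u$. The commutator is supported on sites of $Q^{(2)}$ at distance at least $n$ from $Q$. Apply Theorem~\ref{T:local} to $I'$ with $K=13$ and $\varepsilon=\frac1{10}$, and take a union bound over the sites of $Q$. This shows that for small $\lambda$,
\begin{equation}\label{eq:bad}
\mathbb P(Q\text{ is bad})\leq\delta.
\end{equation}

The next lemma is a block resolvent expansion in the spirit of~\cite{FS}. Let $Q_0$ be the block containing the origin. Call a union of blocks a \emph{cluster} if it contains $Q_0$ and is connected when blocks at distance at most $2$ are joined.

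\begin{Lemma}\label{L:cluster}
If $A$ is large enough, then for small $\lambda$ we have $G_{00}(\zeta)=\sum_YF_Y$, where $Y$ runs over the clusters, $F_Y$ depends only on the potential in $Y^{(4)}$, and
\[
\big(\E|F_Y|^2\big)^{1/2}\leq\lambda^{\#Y}\qquad\text{for }\#Y\geq2.
\]
\end{Lemma}
\begin{proof}
Let $\mathcal B$ be the union of the sets $Q^{(2)}$ over all bad blocks $Q$. Partition $\T_N$ into \emph{cells}. These are the single blocks outside $\mathcal B$, and the connected components of $\mathcal B$, where now blocks at distance $1$ are joined. Every block at distance exactly $2$ from a cell $C$ is good. Indeed, if such a block $Q$ were bad, then $Q^{(2)}\subset\mathcal B$ would meet $C$, and so be contained in $C$.

Let $G_C$ be the resolvent at $\zeta$ of the restriction of $H$ to $C^{(3)}$, extended by zero. Let $\chi_C$ be the indicator function of the set of sites $x$ with $|x-y|\leq1$ for some $y\in C^{(1)}$. Define
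\[
P_C=\chi_CG_C1_C,\qquad \cR_C=-[H_0,\chi_C]G_C1_C,\qquad\text{so that}\qquad (H-\zeta)P_C=1_C-\cR_C.
\]
The commutator is supported in the blocks $Q$ at distance exactly $2$ from $C$. These are good, and $u=G_C1_Cf$ solves $(H-\zeta)u=0$ on $Q^{(1)}\subset C^{(3)}\setminus C$. Summing the squares of the resulting bounds gives $\|\cR_C\|\lesssim\delta/\eta$.

The cells are disjoint and the sets $C^{(2)}$ have bounded overlap. Hence $P=\sum_CP_C$ and $\cR=\sum_C\cR_C$ satisfy $\|P\|\lesssim\eta^{-1}$ and $\|\cR\|\leq\delta^{1/2}$, if $A>24$. Therefore
\[
G_{00}(\zeta)=\sum_{k\geq0}(P\cR^k)_{00}=\sum_{k\geq0}\ \sum_{C_0,\dots,C_k}\big(P_{C_k}\cR_{C_{k-1}}\cdots\cR_{C_0}\big)_{00}.
\]
Let $F_Y$ be the sum of the terms with $C_0\cup\dots\cup C_k=Y$. It vanishes unless $Y$ is a cluster and a union of cells. Whether $Y$ is a union of cells, and what these cells are, is determined by $\mathcal B\cap Y^{(1)}$. So $F_Y$ depends only on the potential in $Y^{(4)}$.

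Suppose that $Y$ consists of $j$ cells. Only $k\geq j-1$ contributes to $F_Y$. By inclusion--exclusion, the contribution of each $k$ is a signed sum of $2^j$ terms $\big(P1_{Y'}(\cR1_{Y'})^k\big)_{00}$, where $Y'\subset Y$ is a union of cells. Thus
\begin{equation}\label{eq:FY}
|F_Y|\lesssim\eta^{-1}\big(2\delta^{1/2}\big)^{j-1}.
\end{equation}

If $\#Y\geq2$ and fewer than half of the blocks of $Y$ lie in $\mathcal B$, then $j-1\geq\#Y/4$. For the opposite case, note that by~\eqref{eq:bad} a block lies in $\mathcal B$ with probability at most $5^d\delta$. These events are independent for blocks at mutual distance greater than $6$. The probability that at least half of the blocks of $Y$ lie in $\mathcal B$ is therefore at most
\[
2^{\#Y}\big(5^d\delta\big)^{\#Y/(2\cdot13^d)}.
\]
Together with~\eqref{eq:FY}, this gives $(\E|F_Y|^2)^{1/2}\leq\eta^{-1}(c_1\delta^{c_2})^{\#Y}$, where $c_1,c_2>0$ depend only on $d$. It remains to take $A$ large.
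\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:uniform}]
Insert the expansion into~\eqref{eq:shift}. The factors $\Xi_x$ with $x\notin Y^{(4)}$ integrate to one, so
\[
g_N(z)=\sum_Y\E(F_Y\Xi_Y),\qquad \Xi_Y=\prod_{x\in Y^{(4)}}\Xi_x,\qquad |\Xi_Y|\leq2^{9^d\#Y}.
\]
There are at most $c_3^j$ clusters with $j$ blocks, where $c_3$ depends only on $d$. By Lemma~\ref{L:cluster}, the clusters other than $Q_0$ contribute $O(\lambda^2)$. For the same reason, $F_{Q_0}-G_{00}(\zeta)=O(\lambda^2)$ in $L_2(\mathbb P)$.

Put $m=m_0(\re z+\ii0)$. By Theorem~\ref{T:local} and~\eqref{eq:basic}, $G_{00}(\zeta)-m=O(\lambda^c)$ in $L_2(\mathbb P)$ for large $N$, uniformly in $z\in\Omega$. Since $\E\,\Xi_{Q_0}=1$,
\[
\E(F_{Q_0}\Xi_{Q_0})=m+\E\big((F_{Q_0}-m)\Xi_{Q_0}\big)=m+O(\lambda^c+\lambda^2).
\]
Decreasing $c$ gives the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
As $N\to\infty$, the functions $g_N$ converge on the upper half-plane to $g(z)=\int(E-z)^{-1}\dd\nu_\lambda(E)$. By Proposition~\ref{P:uniform} and Vitali's theorem, $g$ continues analytically to $\Omega$, and $|g(z)-m_0(\re z+\ii0)|\leq\lambda^c$ there. By Stieltjes inversion, $\rho_\lambda=\pi^{-1}\im g$ on $\Omega\cap\R$. As $\rho_0(E)=\pi^{-1}\im m_0(E+\ii0)$, the theorem follows.
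\end{proof}

\section{Some applications}\label{S:apps}

We first return to the Dixmier trace. Theorem~\ref{T:main} makes~\eqref{eq:dixmier} stable under weak disorder, however sharply $f$ is localised in energy.

\begin{Corollary}
Let $d\in\{2,3\}$ and $0<\lambda<\lambda_0$. Almost surely, for every extended limit $\omega$ and every continuous $f$ supported in $I$,
\[
\big|\Tr_\omega(f(H)M_w)-\Tr_\omega(f(H_0)M_w)\big|\leq\lambda^c\|f\|_{L_1(\R)}.
\]
\end{Corollary}
\begin{proof}
By~\cite{AHMSZ}, formula~\eqref{eq:dixmier} holds for every bounded self-adjoint operator on $\ell_2(\Z^d)$ that has a DOS. Apply it to $\arctan H$ and $\arctan H_0$, and use Theorem~\ref{T:main}.
\end{proof}

The remaining consequences hold in all dimensions $d\geq2$. The second says that if eigenfunctions with energy in $I$ exist, then they are spread over more sites than any power of $\lambda^{-1}$.

\begin{Corollary}
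Let $d\geq2$.
\begin{enumerate}\itemsep=0pt
\item[$(i)$] For every $s\in(0,1)$ there is $C_s$ such that $\nu_\lambda(J)\leq C_s|J|^s$ for all intervals $J\subset I$ and all $\lambda>0$.
\item[$(ii)$] Let $K\geq2$. With overwhelming probability, every normalised eigenfunction $\psi$ of $H$ with eigenvalue in $I$ satisfies $|\psi(x)|^2\lesssim\lambda^K$ for all $|x|\leq\lambda^{-K}$.
\end{enumerate}
\end{Corollary}
\begin{proof}
For an interval $J$ with midpoint $E$, we have
\[
\chi_J(H)_{xx}\leq2|J|\im G_{xx}(E+\ii|J|).
\]
For small $\lambda$, Theorem~\ref{T:local} therefore gives $\nu_\lambda(J)\lesssim|J|$ when $\lambda^K\leq|J|\leq\lambda^2$. Longer intervals are handled by covering. For $|J|\leq\lambda^K$, the bound~\eqref{eq:wegner} gives $\nu_\lambda(J)\leq|J|^{1-1/K}$. The same bound handles $\lambda$ away from zero, and $(i)$ follows on taking $K$ large. For $(ii)$, cover $I$ by intervals of length $\lambda^K$, and take a union bound in~\eqref{eq:local} over these intervals and over~$x$.
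\end{proof}

\end{document}
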